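\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fw}{\mathfrak w}
\newcommand{\sA}{\mathsf A}
\newcommand{\sN}{\mathsf N}
\newcommand{\sn}{\mathsf n}
\newcommand{\cT}{\mathcal T^{\vec l}}
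\newcommand{\cP}{\mathcal P^{\vec l}}
\newcommand{\cW}{\mathcal W^{\vec l,\vec m}}
\newcommand{\step}[2]{\medskip\noindent\textsf{\underline{Step #1}: #2.}}

\begin{document}

\title[The discrete curved triangular Hilbert transform]{On the boundedness of the discrete curved triangular Hilbert transform and the pointwise convergence of its ergodic counterpart}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\vec P=(P_1,P_2)$ be a pair of nonconstant integer polynomials and put
$$H_{\vec P}(f_1,f_2)(x,y):=\sum_{t\in\Z\setminus\{0\}}\frac{f_1(x-P_1(t),y)\,f_2(x,y-P_2(t))}{t},\qquad (x,y)\in\Z^2 .$$
When the two degrees differ, we prove that
$$\|H_{\vec P}(f_1,f_2)\|_{\ell^r}\lesssim\|f_1\|_{\ell^{p_1}}\|f_2\|_{\ell^{p_2}},\qquad \tfrac1{p_1}+\tfrac1{p_2}=\tfrac1r,\quad 1<p_1,p_2<\infty,\quad 1\le r<2,$$
and that the estimate persists slightly below $r=1$. We also show that the corresponding series for two commuting measure-preserving transformations converges almost everywhere for $L^2$ inputs.
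\end{abstract}

\maketitle

\section{Introduction}

Fix nonconstant polynomials $P_1,P_2\in\Z[t]$ of degrees $d_1,d_2$, and write $\vec P=(P_1,P_2)$. We study two operators:
\begin{itemize}
\item the \emph{discrete triangular Hilbert transform} along $\vec P$, given for finitely supported $f_1,f_2:\Z^2\to\C$ by $H_{\vec P}:=\lim_{N\to\infty}H_{\vec P,N}$, where
\begin{equation}\label{defH}
H_{\vec P,N}(f_1,f_2)(x,y):=\sum_{0<|t|\le N}\frac{f_1(x-P_1(t),y)\,f_2(x,y-P_2(t))}{t};
\end{equation}
\item the \emph{ergodic bilinear Hilbert transform} along $\vec P$, attached to two commuting invertible measure-preserving maps $U_1,U_2$ of a probability space $(\Omega,\mu)$, with partial sums
\begin{equation}\label{defE}
H^{\Omega}_{\vec P,N}(f_1,f_2)(\omega):=\sum_{0<|t|\le N}\frac{f_1(U_1^{P_1(t)}\omega)\,f_2(U_2^{P_2(t)}\omega)}{t}.
\end{equation}
\end{itemize}
Throughout we impose the \emph{non-resonance} condition
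\begin{equation}\label{nonres}
d_1\neq d_2 .
\end{equation}
The model case is the parabola $\vec P(t)=(t,t^2)$. We call $(p_1,p_2,r)$ a \emph{H\"older triple} if $1<p_1,p_2<\infty$ and $\frac1{p_1}+\frac1{p_2}=\frac1r$.

\subsection{Statement of the results}

\begin{thm}\label{main1}
Assume \eqref{nonres}. For every H\"older triple with $1\le r<2$,
\begin{equation}\label{mainest}
\|H_{\vec P}(f_1,f_2)\|_{\ell^r(\Z^2)}\lesssim_{\vec P,p_1,p_2}\|f_1\|_{\ell^{p_1}(\Z^2)}\|f_2\|_{\ell^{p_2}(\Z^2)} .
\end{equation}
Moreover, every H\"older triple with $r=1$ has a neighborhood, in the set of H\"older triples, on which \eqref{mainest} holds.
\end{thm}

\begin{rem}
The range $1\le r<2$ is the one obtained by Christ, Durcik and Roos \cite{CDR} for the continuous operator along the parabola. We know of no earlier estimate for \eqref{defH} at a H\"older triple that is uniform in $N$.
\end{rem}

\begin{thm}\label{main2}
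Assume \eqref{nonres}. Then
\begin{equation}\label{maxest}
\big\|\sup_{N}|H_{\vec P,N}(f_1,f_2)|\big\|_{\ell^{1,\infty}(\Z^2)}\lesssim_{\vec P}\|f_1\|_{\ell^2}\|f_2\|_{\ell^2}.
\end{equation}
For every system $(\Omega,\mu,U_1,U_2)$ as above and all $f_1,f_2\in L^2(\Omega)$, the sums \eqref{defE} converge almost everywhere as $N\to\infty$.
\end{thm}

Theorem \ref{main2} is the singular counterpart, for two transformations, of the ergodic theorem of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. Theorem \ref{main1} also controls a maximally modulated discrete Radon transform.

\begin{cor}\label{carl}
Assume \eqref{nonres}. For every $1<p<\infty$, the operator
$$f\longmapsto\sup_{\lambda\in\R}\Big|\sum_{t\neq0}f(x-P_1(t))\,\frac{e^{2\pi i\lambda P_2(t)}}{t}\Big|$$
is bounded on $\ell^p(\Z)$.
\end{cor}

\begin{rem}
For $P_1(t)=t$, results of this kind are due to Krause and Roos \cite{KR22,KR23} and Krause \cite{Kr24}. The case $d_1\ge2$ appears to be new.
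\end{rem}

\begin{rem}
We do not treat $r\ge2$ or three or more transformations, and we prove \eqref{maxest} only at the triple $(2,2,1)$. The gain below $r=1$ in Theorem \ref{main1} is not explicit, since it depends on the exponent in the Weyl inequality of \cite{KMPWW}.
\end{rem}

\subsection{Historical background and motivation}

The problem lies where three lines of work meet.

\smallskip
\underline{\textsf{Case 1}: continuous singular integrals.}
\begin{itemize}
\item On the \emph{line}, curved bilinear Hilbert transforms were bounded by Li \cite{Li13} and Lie \cite{Lie15,Lie18}. Hu and Lie treated three functions in \cite{HL23} and reached $r>\frac12$ in \cite{HL25}. For more functions see Guo, Li and Zhan \cite{GLZ}.
\item In the \emph{plane}, the triangular operator along the parabola was bounded in \cite{CDR}, using a smoothing inequality and an anisotropic form of Kova\v c's twisted paraproduct \cite{Kov12}. Other curves are treated in \cite{HsL} and a three-dimensional version in \cite{DFR}. Maximal and variational bounds for the flat triangular Hilbert transform on $L^3\times L^3$ appear in \cite{OAI}; we do not use them.
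\end{itemize}

\underline{\textsf{Case 2}: discrete averages.} Bourgain \cite{Bou89} proved the pointwise ergodic theorem along polynomials. Krause, Mirek and Tao \cite{KMT} obtained the bilinear theorem along $(t,P(t))$ for one transformation. Commuting transformations and distinct degrees were then settled in \cite{KMPWW}.

\smallskip
\underline{\textsf{Case 3}: discrete singular integrals.}
\begin{itemize}
\item The \emph{linear} theory runs from Cotlar's ergodic Hilbert transform \cite{Cot55} to the work of Ionescu and Wainger \cite{IW06} and of Mirek, Stein and Trojan \cite{MST}.
\item The \emph{bilinear} literature known to us concerns one transformation. Demeter \cite{Dem07} treated linear iterates, and primes are considered in \cite{FKLMS}. Along polynomials, Dong and Meng \cite{DM18} proved estimates $\ell^2\times\ell^2\to\ell^{1+\epsilon}$. These lack H\"older scaling and do not transfer to measure-preserving systems.
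\end{itemize}

\subsection{General strategy and structure of the paper}

We follow the scheme of Hu and Lie \cite{HL25}. Each piece of the operator is estimated twice. A smoothing inequality gives exponential decay at one triple. Shifted square functions give a bound with a small loss at the other triples, and interpolation combines the two. The hardest piece is controlled after an exceptional set has been removed, in restricted weak-type fashion. We run this scheme inside the circle method of \cite{KMT,KMPWW}, where the pieces carry an additional parameter: the size $2^l$ of the denominators.

This parameter changes the balance between the components:
\begin{itemize}
\item the \emph{diagonal} component carries two square functions, so its single-scale decay can simply be summed;
\item the \emph{low oscillatory} component is a twisted paraproduct with a matrix coefficient of size $4^l$. One scale gains $2^{-cl}$ for a very small $c$, while estimating the matrix entry by entry loses $2^{Cl}$.
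\end{itemize}
The main new ingredient, Proposition \ref{dyadic}, shows that the single-scale gain survives the sum over all scales, even for maximal truncations. Its proof uses Kova\v c's telescoping of the box norm \cite{Kov12} and a resolvent Bellman function. The idea of bounding a resolvent perturbation and then extrapolating in the parameter is modeled on the proofs of the matrix Carleson embedding theorem in \cite{NPTV,CT19}. The reduction of a supremum to finitely many jump times is in the spirit of \cite{Bou89}.

Section 2 proves Theorem \ref{main1}; its core is Subsection \ref{secdecay}. Section 3 derives Theorem \ref{main2} and Corollary \ref{carl}.

\section{The discrete curved triangular Hilbert transform}

\subsection{Preliminaries}

Write $e(\xi):=e^{2\pi i\xi}$ and $d:=\max(d_1,d_2)$. Constants $c,C>0$ may depend on $\vec P$ and on the exponents, and may change from line to line. The symbol $\E$ with a subscript such as $x\in I$ denotes a normalized average. One-dimensional operators and Fourier transforms act on a function with index $i\in\{1,2\}$ in its $i$-th variable. We write $\fa(D)$ for the Fourier multiplier with symbol $\fa$, and $\mathcal M$ for the Hardy--Littlewood maximal operator.

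For $l\ge1$ let $\mathcal R_l\subset\mathbb Q/\Z$ be the set of fractions with denominator at most $2^l$. It has at most $4^l$ elements, which are $4^{-l}$-separated. Put $\Sigma_1:=\mathcal R_1$ and $\Sigma_l:=\mathcal R_l\setminus\mathcal R_{l-1}$ for $l\geq2$. Let
$$\mathcal A_N(f_1,f_2)(x,y):=\frac1N\sum_{t=1}^Nf_1(x-P_1(t),y)f_2(x,y-P_2(t)).$$
We rely on three known theorems.

\begin{thmA}[{\cite[Theorem 6.1 and the main theorem]{KMPWW}}]
Assume \eqref{nonres}.
\begin{enumerate}
\item[(i)] Let $\varrho,N\ge1$. Suppose that, for some $i$, $\widehat{f_i}$ vanishes within distance $\varrho N^{-d_i}$ of every fraction with denominator at most $\varrho$. Then
$$\|\mathcal A_N(f_1,f_2)\|_1\lesssim(\varrho^{-c}+N^{-c})\|f_1\|_2\|f_2\|_2 .$$
\item[(ii)] The operator $\sup_N|\mathcal A_N|$ maps $\ell^2\times\ell^2$ to $\ell^1$. For bounded inputs, the corresponding averages on $(\Omega,\mu,U_1,U_2)$ converge almost everywhere.
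\end{enumerate}
\end{thmA}

\begin{thmB}[{\cite{KMPWW}; see also \cite{KMSZ}}]
Let $q\ge2$ be even. There is $C_q$ with the following property. Let $\fa:\R\to\ell^2$ be supported in $|\xi|\le2^{-C_ql}$, and let $\|\fa\|_{M_q}$ be the norm of $\fa(D):L^q(\R)\to L^q(\R;\ell^2)$. For $q'\le p\le q$ and every $\delta>0$, the multiplier $\sum_{\theta\in\mathcal R_l}\fa(\xi-\theta)$ maps $\ell^p(\Z)$ to $\ell^p(\Z;\ell^2)$ with norm $\lesssim_{q,\delta}2^{\delta l}\|\fa\|_{M_q}$.
\end{thmB}

\begin{thmC}[{\cite[Theorem 2]{CDR}}]
Suppose that
$$|\partial_\xi^\alpha\partial_\zeta^\beta\widehat{\mathcal K}(\xi,\zeta)|\lesssim(|\xi|^{1/d_1}+|\zeta|^{1/d_2})^{-d_1\alpha-d_2\beta}$$
up to a large finite order. Then $\iint F_1(x-u,y)F_2(x,y-v)\mathcal K(u,v)\,du\,dv$ is bounded from $L^{p_1}(\R^2)\times L^{p_2}(\R^2)$ to $L^r(\R^2)$ for every H\"older triple with $\frac12<r<2$.
\end{thmC}

For $b\in\Z$ let $\Pi_{l,b}[\fa]$ be the multiplier operator with symbol $\sum_{\theta\in\Sigma_l}e(-\theta b)\fa(\xi-\theta)$. This symbol equals $e(-\xi b)\sum_{\theta\in\Sigma_l}\fa_b(\xi-\theta)$, where $\fa_b(\xi):=e(\xi b)\fa(\xi)$. Hence, under the hypotheses of Theorem B and uniformly in $b$,
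\begin{equation}\label{IW}
\|\Pi_{l,b}[\fa]f\|_{\ell^p(\ell^2)}\lesssim_\delta2^{\delta l}\|\fa\|_{M_q}\|f\|_p .
\end{equation}

Fix an even smooth $\vp$ with $\one_{[-1,1]}\le\vp\le\one_{[-2,2]}$, and put $\psi(\xi):=\vp(\xi)-\vp(2\xi)$. Let $\mathsf E_u$ be the averaging operator over the dyadic intervals of length $2^u$ in $\Z$. If $\wid\hat g$ is supported in $|\xi|\simeq2^{-v}$, then
\begin{equation}\label{ortho}
\|(1-\mathsf E_u)g\|_2\lesssim2^{u-v}\|g\|_2,\qquad\|\mathsf E_ug\|_2\lesssim2^{(v-u)/2}\|g\|_2 .
\end{equation}
The first bound is Poincar\'e's inequality. For the second, with $v\le u$, write $g$ as the discrete derivative of $G$. Then $\|G\|_2\lesssim2^v\|g\|_2$, and
$$\|\mathsf E_ug\|_2^2\lesssim2^{-u}\sum_{a\in2^u\Z}|G(a)|^2\lesssim2^{-u-v}\|G\|_2^2 .$$
Summing over frequency annuli, and using duality for the second estimate, we get (compare \cite{JSW})
\begin{equation}\label{JSW}
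\sum_{u\ge2}\|(\vp(2^uD)-\mathsf E_u)g\|_2^2\lesssim\|g\|_2^2,\qquad
\|(1-\vp(D/w))\mathsf E_ug\|_2\lesssim(2^uw)^{-1/2}\|g\|_2
\end{equation}
for $0<w<\frac14$. These estimates also hold for Hilbert-valued functions.

\subsection{The decomposition and the treatment of the minor arcs}

Put $K_k(t):=\psi(2^{-k}t)/t$. Then $\int K_k=0$, and $H_{\vec P}=\sum_{k\ge0}T_k$, where
$$T_k(f_1,f_2)(x,y):=\sum_{t\ne0}K_k(t)f_1(x-P_1(t),y)f_2(x,y-P_2(t)).$$
All sums in $k$ are cut off at an arbitrary index $k_1$, on which no constant depends. Sum by parts and apply Theorem A(i) to $\vec P(t)$ and $\vec P(-t)$. This gives
\begin{equation}\label{weyl}
\|T_k(f_1,f_2)\|_1\lesssim(\varrho^{-c}+2^{-ck})\|f_1\|_2\|f_2\|_2
\end{equation}
whenever some $\widehat{f_i}$ vanishes within distance $\varrho2^{-kd_i}$ of the fractions with denominator at most $\varrho$.

Fix a H\"older triple with $1\le r<2$. In reciprocal exponents, prolong slightly the segment from $(2,2,1)$ to this triple. We reach an auxiliary H\"older triple that still has $1\le r<2$. Choose an even $q$ such that the input exponents of both triples lie in $[q',q]$. Bilinear Riesz--Thorin interpolation \cite[Section 7.2]{Gra} gives the following principle.
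\begin{itemize}
\item[($*$)] If a family of operators with a size parameter $h$ has norm $O(2^{-ch})$ at $(2,2,1)$, and norm $O_\delta(2^{\delta h})$ for all $\delta>0$ at the auxiliary triple, then it has norm $O(2^{-c'h})$ at the fixed triple.
\end{itemize}

Take an integer $C_0\ge\max(C_q+1,7d+5)$ so large that $|P_i'(t)|\simeq|t|^{d_i-1}$ for $|t|\ge2^{C_0}$. Set $\ep:=1/(10C_0)$ and $L_k:=\lfloor\ep k\rfloor$. For $\vec l=(l_1,l_2)$ with $l_i\ge1$ we write
$$l:=\max(l_1,l_2),\qquad\sN:=4^l,\qquad w:=2^{-C_0l},\qquad Q:=2^{C_0l}(2^l)!\,.$$
The index $\vec l$ is used only at the scales $k\ge l/\ep$. At these scales $2^{L_k+1-k}\le2^{-k/2}\le w$.

For $g_i:\Z^2\to\C^{\Sigma_{l_i}}$ define
\begin{align*}
B(g_1,g_2)(x,y)&:=\sum_{\theta\in\Sigma_{l_1},\,\vartheta\in\Sigma_{l_2}}G(\theta,\vartheta)\,e(\theta x+\vartheta y)\,g_{1,\theta}(x,y)\,g_{2,\vartheta}(x,y),\\
G(\theta,\vartheta)&:=\E_{b\bmod Q}\,e(-\theta P_1(b)-\vartheta P_2(b)).
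\end{align*}
Note that $|B(g_1,g_2)|\le\sN|g_1||g_2|$. Put
$$h_{1,\theta}:=\vp(D/w)\big(e(-\theta x)f_1\big),\qquad h_{2,\vartheta}:=\vp(D/w)\big(e(-\vartheta y)f_2\big).$$
By Plancherel's theorem, $\|h_i\|_2\le\|f_i\|_2$. For symbols $\fa_1,\fa_2$ supported in $[-w,w]$ we set
\begin{equation}\label{tensor}
\cT[\fa_1\otimes\fa_2](f_1,f_2):=B(\fa_1(D)h_1,\fa_2(D)h_2)=\E_{b\bmod Q}\prod_{i=1}^2\Pi_{l_i,P_i(b)}[\fa_i]f_i ,
\end{equation}
and we extend $\cT[\cdot]$ by linearity to integrals of tensor products. By \eqref{IW} and Minkowski's inequality, for $r\ge1$,
\begin{equation}\label{tensorbd}
\|\cT[\fa_1\otimes\fa_2](f_1,f_2)\|_r\lesssim_\delta2^{\delta l}\prod_{i=1}^2\|\fa_i\|_{M_q}\|f_i\|_{p_i}.
\end{equation}

\begin{lem}\label{arith}
If $\widehat{g_1}$ and $\widehat{g_2}$ are supported in $[-2w,2w]$, then $\|B(g_1,g_2)\|_1\lesssim2^{-cl}\|g_1\|_2\|g_2\|_2$. Consequently, with $S:=\vp(D/w)$, arbitrary $g_1,g_2$ satisfy
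\begin{equation}\label{arithgen}
\|B(g_1,g_2)\|_1\lesssim2^{-cl}\|g_1\|_2\|g_2\|_2+\sN\big(\|(1-S)g_1\|_2\|g_2\|_2+\|g_1\|_2\|(1-S)g_2\|_2\big).
\end{equation}
\end{lem}

\begin{proof}
We may assume $l\ge2$. Put $F_1:=\sum_\theta e(\theta x)g_{1,\theta}$ and $F_2:=\sum_\vartheta e(\vartheta y)g_{2,\vartheta}$, so that $\|F_i\|_2=\|g_i\|_2$. Let $N:=2^{7l}$. Translation by $P_i(t)$ with $1\le t\le N$ changes $g_i$ by $O(N^dw\|g_i\|_2)$ in $\ell^2$. Also, the average of $e(-\theta P_1(t)-\vartheta P_2(t))$ over $1\le t\le N$ is $G(\theta,\vartheta)+O(4^l/N)$. Hence
$$\|\mathcal A_N(F_1,F_2)-B(g_1,g_2)\|_1\lesssim16^l(N^dw+4^l/N)\|g_1\|_2\|g_2\|_2\lesssim2^{-l}\|g_1\|_2\|g_2\|_2 .$$
If $l_i=l$, the spectrum of $F_i$ is at distance at least $4^{-l}-2w$ from $\mathcal R_{l-1}$. So Theorem A(i) applies with $\varrho=2^{l-1}$. To get \eqref{arithgen}, split $g_i=Sg_i+(1-S)g_i$.
\end{proof}

Let $\fm_k(\xi,\zeta):=\int K_k(t)e(-\xi P_1(t)-\zeta P_2(t))\,dt$.

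\begin{lem}\label{approx}
Let $k\ge l/\ep$, and let $|\fa_i|\le1$ be supported in $|\xi|\le2^{L_k+1-kd_i}$. Then
$$\big\|T_k\big(\Pi_{l_1,0}[\fa_1]f_1,\Pi_{l_2,0}[\fa_2]f_2\big)-\cT[\fm_k\cdot(\fa_1\otimes\fa_2)](f_1,f_2)\big\|_1\lesssim2^{-k/2}\|f_1\|_2\|f_2\|_2 .$$
\end{lem}

\begin{proof}
Fix $(\theta,\vartheta)$. Let $u_1,u_2$ be the band-limited extensions of $\fa_1(D)h_{1,\theta}$ and $\fa_2(D)h_{2,\vartheta}$ to real values of the first and second variable, respectively. Put
$$\Phi(t):=K_k(t)\,u_1(x-P_1(t),y)\,u_2(x,y-P_2(t)).$$
The sequence $e(-\theta P_1(t)-\vartheta P_2(t))$ has a period at most $4^l$ and mean $G(\theta,\vartheta)$. Comparing sums and integrals on each residue class gives
$$\Big|\sum_te(-\theta P_1(t)-\vartheta P_2(t))\Phi(t)-G(\theta,\vartheta)\int\Phi\Big|\le4^l\int|\Phi'| .$$
By Plancherel and Cauchy--Schwarz, the sum of $\int|\Phi'|$ over $(x,y)$ is $O(2^{L_k-k}\|f_1\|_2\|f_2\|_2)$. There are at most $16^l$ pairs $(\theta,\vartheta)$, and $64^l2^{L_k-k}\le2^{-k/2}$.
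\end{proof}

Define
$$\fn_k(\xi,\zeta):=\fm_k(\xi,\zeta)\,\vp(2^{kd_1-L_k}\xi)\,\vp(2^{kd_2-L_k}\zeta),\qquad\mathcal E_k:=T_k-\sum_{l_1,l_2\le L_k}\cT[\fn_k].$$
For $L_k\ge1$, the multiplier $\sum_{l_i\le L_k}\Pi_{l_i,0}[\vp(2^{kd_i-L_k}\cdot)]$ is an $\ell^2$ contraction. Its symbol equals $1$ on the arcs of \eqref{weyl} with $\varrho=2^{L_k}$. Thus \eqref{weyl} and Lemma \ref{approx} show that $\mathcal E_k$ has norm $O(2^{-ck})$ at $(2,2,1)$. By \eqref{tensorbd} it has norm $O_\delta(2^{\delta k})$ at the auxiliary triple. So ($*$) gives
\begin{equation}\label{minor}
\|\mathcal E_k(f_1,f_2)\|_r\lesssim2^{-ck}\|f_1\|_{p_1}\|f_2\|_{p_2}.
\end{equation}

It remains to split $\fn_k$. Put
\begin{align*}
\vp_{i,k}(\xi)&:=\vp(2^{kd_i}\xi),\\
\fd^m_{i,k}(\xi,t)&:=\psi(2^{kd_i-m}\xi)\big(e(-\xi P_i(t))-\one_{m\le0}\big),\\
\nu_{i,k}(\xi)&:=\vp(2^{kd_i-L_k}\xi)\int K_k(t)e(-\xi P_i(t))\,dt .
\end{align*}
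Then $\vp(2^{kd_i-L_k}\xi)e(-\xi P_i(t))=\vp_{i,k}(\xi)+\sum_{m\le L_k}\fd^m_{i,k}(\xi,t)$. We multiply these two identities and integrate against $K_k$. Since $\int K_k=0$, we obtain
\begin{equation}\label{split}
\fn_k=\underbrace{\vp_{1,k}\otimes\nu_{2,k}+\nu_{1,k}\otimes\vp_{2,k}}_{\text{low oscillatory}}+\underbrace{\sum_{m_1,m_2\le L_k}\fw_k^{\vec m}}_{\text{diagonal}},\qquad
\fw_k^{\vec m}:=\int K_k(t)\,\fd^{m_1}_{1,k}(\cdot,t)\otimes\fd^{m_2}_{2,k}(\cdot,t)\,dt .
\end{equation}
By non-stationary phase, the functions $\nu_{i,k}(2^{-kd_i}\cdot)$ form a bounded family in the Schwartz space, and they vanish at $0$. The two low oscillatory terms are symmetric, because we never use which of $d_1,d_2$ is larger. We treat only the first.

\subsection{Treatment of the diagonal component}

Let $|\vec m|:=\max(|m_1|,|m_2|)$ and
$$\cW:=\sum_{k:\ L_k\ge\max(l,m_1,m_2)}\big|\cT[\fw^{\vec m}_k](f_1,f_2)\big| .$$

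\begin{prop}\label{diag}
At $(2,2,1)$ and at the fixed triple, $\|\cW\|_r\lesssim2^{-c(l+|\vec m|)}\|f_1\|_{p_1}\|f_2\|_{p_2}$.
\end{prop}

\begin{proof}
\emph{Decay at $(2,2,1)$.} Let $f_{i,k}$ be the sharp Fourier restriction of $f_i$ to $\Sigma_{l_i}+\operatorname{supp}\psi(2^{kd_i-m_i}\cdot)$. The $k$-th term depends only on $f_{1,k},f_{2,k}$, and $\sum_k\|f_{i,k}\|_2^2\lesssim\|f_i\|_2^2$. By Cauchy--Schwarz it is enough to bound a single scale.

On the support of $K_k$ we have $|\fd^m_{i,k}|\lesssim2^{\min(m,0)}$. So Lemma \ref{arith} bounds the norm of $\cT[\fw_k^{\vec m}]$ by
\begin{equation}\label{b1}
C\,2^{-cl}\,2^{\min(m_1,0)+\min(m_2,0)} .
\end{equation}
Suppose now that $m_1=\max(m_1,m_2)>0$; the case of $m_2$ is symmetric. With $\psi_i:=\psi(2^{kd_i-m_i}\cdot)$,
$$\fw_k^{\vec m}=\fm_k\cdot(\psi_1\otimes\psi_2)-\one_{m_2\le0}\,\big(\fm_k(\cdot,0)\psi_1\big)\otimes\psi_2 .$$
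The second term has norm $O(2^{-m_1})$, by non-stationary phase and Lemma \ref{arith}. For the first we use Lemma \ref{approx}. The spectrum of $\Pi_{l_1,0}[\psi_1]f_1$ is at distance at least $2^{m_1-1-kd_1}$ from $\Sigma_{l_1}$, and at distance at least $\frac124^{-L_k}$ from the rest of $\mathcal R_{L_k}$. Hence \eqref{weyl} applies with $\varrho\simeq2^{m_1}$. Since $m_1\le k$, the norm of the first term is $O(2^{-cm_1})$. The geometric mean of this bound and \eqref{b1} proves the claim.

\emph{Small loss at the auxiliary triple.} By \eqref{tensor} and Cauchy--Schwarz,
$$\cW\le\E_{b\bmod Q}\int|K_0(t)|\prod_{i=1}^2\Big(\sum_k\big|\Pi_{l_i,P_i(b)}[\fd^{m_i}_{i,k}(\cdot,2^kt)]f_i\big|^2\Big)^{1/2}dt .$$
For fixed $|t|\le2$, the $\ell^2$-valued symbol $(\fd^m_{i,k}(\cdot,2^kt))_k$ defines a shifted square function. It is bounded on $L^2(\R)$ by Plancherel. Its $k$-th kernel consists of at most two bumps of width $2^{u}$, $u=kd_i-m$, shifted by $O(2^{u+|m|})$. The H\"ormander integral for an increment $a$ is therefore at most
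$$C\sum_{u\in\Z}\min\big(1,\,|a|2^{-u},\,2^{u+|m|}/|a|\big)\lesssim1+|m| .$$
So the $M_q$ norm of the symbol is $O(1+|m|)$, and \eqref{IW} gives
$$\|\cW\|_r\lesssim_\delta2^{\delta l}(1+|\vec m|)^2\|f_1\|_{p_1}\|f_2\|_{p_2}.$$
We linearize the absolute values and apply ($*$).
\end{proof}

\subsection{Treatment of the low oscillatory component: bounds with a small loss}

Put
$$\cP:=\sum_{k\ge l/\ep}\cT[\vp_{1,k}\otimes\nu_{2,k}].$$

\begin{prop}\label{nodecay}
At the auxiliary triple, $\|\cP(f_1,f_2)\|_r\lesssim_\delta2^{\delta l}\|f_1\|_{p_1}\|f_2\|_{p_2}$ for every $\delta>0$.
\end{prop}

\begin{proof}
We first discretize Theorem C. Let $a\ge1$, and let $k$ run over any finite set of scales with $2^{k/2}\ge a$ and $k\geq1/\ep$. Put $\mathcal K(u,v):=\sum_ka^2\check\vp_{1,k}(au)\check\nu_{2,k}(av)$. We claim that, uniformly in $a$ and for every H\"older triple with $\frac12<r<2$,
\begin{equation}\label{scalar}
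\Big\|\sum_{u,v\in\Z}\mathcal K(u,v)g_1(x-u,y)g_2(x,y-v)\Big\|_r\lesssim\|g_1\|_{p_1}\|g_2\|_{p_2}.
\end{equation}
For $a=1$ the kernel satisfies the hypothesis of Theorem C, and the norm on $\R^2$ is invariant under dilations. Extend $g_1,g_2$ to functions that are constant on unit squares. The $k$-th kernel is a product of bumps of widths at least $2^{k/2}$. So on each unit square the continuous and discrete operators differ by $O(\sum_k2^{-k/2}\mathcal Mg_1\,\mathcal Mg_2)$. This proves \eqref{scalar}.

Let $k_\sharp:=\lceil2\log_2(4Q)\rceil$, so that $\log k_\sharp\lesssim l$.

\smallskip\noindent\fbox{\textsf{Case I: $k\le k_\sharp$.}} Let $k'=\min(k_\sharp,k_1)$. Write $\vp_{1,k}=\sum_{j=k}^{k'}\fa_j$, where $\fa_j:=\vp_{1,j}-\vp_{1,j+1}$ for $j<k'$ and $\fa_{k'}:=\vp_{1,k'}$. With $j,k$ running over $[l/\ep,k']$,
$$\sum_k\vp_{1,k}\otimes\nu_{2,k}=\int_0^1\Big(\sum_{n=0}^{k_\sharp}e(-n\tau)\Big)\Big(\sum_je(j\tau)\fa_j\Big)\otimes\Big(\sum_ke(-k\tau)\nu_{2,k}\Big)\,d\tau .$$
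The first factor has $L^1$ norm $O(l)$. The other two are Mikhlin multipliers, uniformly in $\tau$. Apply \eqref{tensorbd}.

\smallskip\noindent\fbox{\textsf{Case II: $k>k_\sharp$.}} Now all symbols are supported in $|\xi|\le1/(4Q)$, so we can pass to residue classes, as in \cite{MSW,KMT}. Fix $b$ in \eqref{tensor} and put $g_i:=\Pi_{l_i,P_i(b)}[\vp(4Q\,\cdot)]f_i$. By \eqref{IW}, $\|g_i\|_{p_i}\lesssim_\delta2^{\delta l}\|f_i\|_{p_i}$. For $\fa$ supported in $|\xi|\le1/(4Q)$, the function $\Pi_{l_i,P_i(b)}[\fa]f_i$ is obtained from $g_i$ by the multiplier $\sum_{\theta\in Q^{-1}\Z}\fa(\xi-\theta)$. Its kernel is $Q\check\fa(u)\one_{Q\Z}(u)$. On each coset of $Q\Z^2$ we therefore obtain the operator in \eqref{scalar} with $a=Q$. Sum over the cosets by H\"older's inequality, and then average in $b$.
\end{proof}

\subsection{Treatment of the low oscillatory component: decay in $l$}\label{secdecay}

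The goal of this subsection is the following estimate.

\begin{prop}\label{decay}
$\|\cP(f_1,f_2)\|_1\lesssim2^{-cl}\|f_1\|_2\|f_2\|_2$.
\end{prop}

We deduce it from a statement that involves no arithmetic. Let $\sN\ge2$, and let $\mathcal G(x,y)$ be $\sN\times\sN$ matrices whose entries have modulus at most $1$. Put $B(g_1,g_2):=g_2^{\mathsf T}\mathcal Gg_1$. After adding zero coordinates, our earlier map $B$ has this form.

Let $(u_k)$ and $(v_k)$, $k_0\le k\le k_1+1$, be increasing sequences of nonnegative integers. For $X,Z\in\ell^2(\Z^2;\C^{\sN})$ let $X_k:=\mathsf E_{u_k}X$, with the average taken in $x$, and $Z_k:=\mathsf E_{v_k}Z$, with the average taken in $y$. Define
$$\mathcal S_j=\mathcal S_j(X,Z):=\sum_{k=j}^{k_1}B(X_k,Z_k-Z_{k+1}),\qquad k_0\le j\le k_1+1 .$$
For a sequence $(a_j)$, let $\mathcal N_\gamma(a_j)$ be the largest number of pairs $j_1<j_1'\le j_2<j_2'\le\cdots$ with $|a_{j_n}-a_{j_n'}|>\gamma$. The spaces $L^2(I)$ below carry normalized counting measure.

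\begin{prop}\label{dyadic}
Let $\sN^{-1}\le\eta\le\sN$. Suppose that
\begin{equation}\label{test}
\E_{(x,y)\in I\times J}\big|Y'(x)^{\mathsf T}\mathcal G(x,y)Y(y)\big|\le\eta\,\|Y'\|_{L^2(I)}\|Y\|_{L^2(J)}
\end{equation}
for all dyadic intervals with $|I|\ge2^{u_{k_0}}$, $|J|\ge2^{v_{k_0}}$, and all $\C^{\sN}$-valued $Y,Y'$. Then for every $\delta>0$:
\begin{enumerate}
\item[(i)] $\|\mathcal S_{k_0}\|_1\lesssim_\delta\eta\sN^\delta\|X\|_2\|Z\|_2$;
\item[(ii)] $\|\sup_j|\mathcal S_j|\|_{1,\infty}\lesssim_\delta\eta\sN^\delta\|X\|_2\|Z\|_2$;
\item[(iii)] for every $\gamma>0$ there is $M=M(\gamma,\sN)$ such that $\#\{\mathcal N_\gamma(\mathcal S_j)>M\}\le\gamma V$ whenever $\|X\|_2^2,\|Z\|_2^2\le V$.
\end{enumerate}
\end{prop}

Let us first derive Proposition \ref{decay}. Put $\Delta_u:=\mathsf E_u-\mathsf E_{u+1}$. We write
\begin{equation}\label{todyadic}
\cT[\vp_{1,k}\otimes\nu_{2,k}](f_1,f_2)=\mathsf e_k+\sum_{s\ge-k/2}B\big(\mathsf E_{kd_1}h_1,\ \Delta_{kd_2+s}\nu_{2,k}(D)h_2\big),
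\end{equation}
where
$$\mathsf e_k=B\big((\vp_{1,k}(D)-\mathsf E_{kd_1})h_1,\ \nu_{2,k}(D)h_2\big)+B\big(\mathsf E_{kd_1}h_1,\ (1-\mathsf E_{kd_2-\lfloor k/2\rfloor})\nu_{2,k}(D)h_2\big).$$
For the first term of $\mathsf e_k$ we use \eqref{arithgen}, both parts of \eqref{JSW}, and $\sum_k|\nu_{2,k}|^2\lesssim1$. The second term has $\ell^1$ norm $O(\sN2^{-k/2}\|h_1\|_2\|h_2\|_2)$ by Poincar\'e's inequality. Altogether
\begin{equation}\label{errsum}
\sum_{k\ge l/\ep}\|\mathsf e_k\|_1\lesssim\Big(2^{-cl}+\sum_{k\ge l/\ep}\sN(2^kw)^{-1/2}\Big)\|h_1\|_2\|h_2\|_2\lesssim2^{-cl}\|f_1\|_2\|f_2\|_2 .
\end{equation}
For fixed $s$, the remaining terms in \eqref{todyadic} are the summands of $\mathcal S_{k_0}(h_1,Z^s)$, with
$$k_0=\max(l/\ep,-2s),\qquad u_k=kd_1,\qquad v_k=kd_2+s,\qquad Z^s:=\sum_{k\ge k_0}\Delta_{kd_2+s}\nu_{2,k}(D)h_2 .$$
On the annulus $|\xi|\simeq2^{-kd_2-n}$ we have $|\nu_{2,k}|\lesssim2^{-|n|}$. By \eqref{ortho}, $\Delta_{kd_2+s}$ has norm $O(2^{-|n-s|/2})$ on functions with spectrum in this annulus. Hence
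\begin{equation}\label{Zs}
\|Z^s\|_2\lesssim\sum_n2^{-|n|-|n-s|/2}\|h_2\|_2\lesssim2^{-|s|/2}\|f_2\|_2 .
\end{equation}
To verify \eqref{test}, apply \eqref{arithgen} to $g_1=\one_{I\times J}Y(y)$ and $g_2=\one_{I\times J}Y'(x)$. Both sides of the rectangle have length at least $2^{l/(2\ep)}=w^{-5}$. So by \eqref{JSW} the second term in \eqref{arithgen} is $O(\sN w^2\|g_1\|_2\|g_2\|_2)$. Thus \eqref{test} holds with $\eta\simeq2^{-cl}$. Part (i) with a small $\delta$, together with \eqref{errsum} and \eqref{Zs}, proves Proposition \ref{decay}.

\medskip
We turn to the proof of Proposition \ref{dyadic}.

\step{I}{The tree and the box energy}
Let $\mathcal Q_k$ be the partition of $\Z^2$ into dyadic rectangles of size $2^{u_k}\times2^{v_k}$. Let $\mathcal I_k$ be the partition into dyadic rectangles of size $2^{u_k}\times2^{v_{k+1}}$, and put $\mathcal I:=\bigcup_{k_0\le k\le k_1}\mathcal I_k$. One passes from $\mathcal Q_{k+1}$ to $\mathcal I_k$ by an \emph{$x$-split}, and from $\mathcal I_k$ to $\mathcal Q_k$ by a \emph{$y$-split}. We write $\E_{R'}$ for the average over the children $R'$ of a rectangle $R$.

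Given a matrix-valued function $\mathcal U$ and $R=I\times J$, define $\sA_R:L^2(J)\to L^2(I)$ by
$$(\sA_RY)(x):=\E_{y\in J}\,\mathcal U(x,y)Y(y).$$
Put
$$\Gamma_R:=\sA_R\sA_R^*,\qquad\mathcal H(R):=\|\Gamma_R\|_{HS}^2=\|\sA_R^*\sA_R\|_{HS}^2 .$$
In an $x$-split, $\sA_R^*\sA_R=\E_{R'}\sA_{R'}^*\sA_{R'}$. In a $y$-split, $\Gamma_R=\E_{R'}\Gamma_{R'}$. Therefore
\begin{equation}\label{box}
\E_{R'}\mathcal H(R')-\mathcal H(R)\ \begin{cases}\ \ge0&\text{in an $x$-split},\\ \ =\alpha_R:=\E_{R'}\|\Gamma_{R'}-\Gamma_R\|_{HS}^2&\text{in a $y$-split}.\end{cases}
\end{equation}
We also set $X_R(y):=\E_{x\in I}X(x,y)$ and $Z_R(x):=\E_{y\in J}Z(x,y)$. By orthogonality,
\begin{equation}\label{Zsq}
\sum_{R\in\mathcal I}|R|\,\E_{R'}\|Z_{R'}-Z_R\|^2\le\|Z\|_2^2 .
\end{equation}

\step{II}{A resolvent Bellman function}
Let $|f_3|\le1$ and take $\mathcal U:=\eta^{-1}f_3\mathcal G$. By \eqref{test}, $\|\sA_R\|\le1$ for every rectangle in the tree. Also $\|\mathcal U(x,y)\|_{HS}\le\Lambda:=\sN/\eta$, and $1\le\Lambda\le\sN^2$.

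For $R\in\mathcal I$, a child $R'=I\times J'$ and $Y\in L^2(J)$, put $\nabla_{R'}Y:=\sA_{R'}(Y|_{J'})-\sA_RY$. For a family $(Y_R)$ define the seminorm
$$\Theta(Y_R):=\Big(\sum_{R\in\mathcal I}|R|\,\E_{R'}\|\nabla_{R'}Y_R\|^2\Big)^{1/2}.$$
Since $\E_{R'}(Z_{R'}-Z_R)=0$, we have
$$\sum_{x,y}f_3\,\mathcal S_{k_0}=\eta\sum_{R\in\mathcal I}|R|\,\E_{R'}\E_{x\in I}\,(Z_{R'}-Z_R)^{\mathsf T}\nabla_{R'}X_R .$$
By \eqref{Zsq}, part (i) follows once we show that
\begin{equation}\label{goal}
\Theta(X_R)\lesssim_\sigma\Lambda^{1/\sigma}\|X\|_2\qquad\text{for every integer }\sigma\ge1 .
\end{equation}

For $0<z\le\frac12$ consider the functional on $L^2(J)$
$$\mathcal J_R(Y):=2\operatorname{Re}\langle X_R,Y\rangle-\|Y\|^2+z\|\sA_RY\|^2,\qquad\mathcal B(R):=\max_Y\mathcal J_R(Y).$$
The maximum is attained at $Y_{R,z}:=(1-z\sA_R^*\sA_R)^{-1}X_R$, and
$$0\le\mathcal B(R)=\langle X_R,Y_{R,z}\rangle\le2\,\E_{R}|X|^2 .$$
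For every $Y\in L^2(J)$ we have the identities
\begin{align*}
\E_{R'}\mathcal J_{R'}(Y)&=\mathcal J_R(Y)&&\text{in an $x$-split},\\
\E_{R'}\mathcal J_{R'}(Y|_{J'})&=\mathcal J_R(Y)+z\,\E_{R'}\|\nabla_{R'}Y\|^2&&\text{in a $y$-split}.
\end{align*}
The first holds because $\E_{R'}X_{R'}=X_R$ and $\sA_{R'}Y$ is a restriction of $\sA_RY$. The second holds because $X_{R'}=X_R|_{J'}$ and $\E_{R'}\sA_{R'}(Y|_{J'})=\sA_RY$.

Take $Y=Y_{R,z}$. Then $\E_{R'}\mathcal B(R')-\mathcal B(R)$ is nonnegative in an $x$-split, and it is at least $z\,\E_{R'}\|\nabla_{R'}Y_{R,z}\|^2$ in a $y$-split. Telescoping over the tree gives a bound that does not depend on $\sN$:
\begin{equation}\label{bell}
\Theta(Y_{R,z})^2\le2z^{-1}\|X\|_2^2 .
\end{equation}

\step{III}{Extrapolation to $z=0$}
Let $\sigma z\le\frac12$. We apply the identity
$$\sum_{n=0}^\sigma(-1)^n\binom\sigma n\frac1{1-nza}=\frac{\sigma!\,(-za)^\sigma}{\prod_{n=1}^\sigma(1-nza)},\qquad0\le a\le1,$$
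to $a=\sA_R^*\sA_R$. It yields
\begin{equation}\label{extrap}
X_R=\sum_{n=1}^\sigma(-1)^{n+1}\binom\sigma nY_{R,nz}+\sA_R^*\zeta_R,
\end{equation}
where
$$\zeta_R:=\sigma!\,(-z)^\sigma\,\Gamma_R^{\sigma-1}\prod_{n=1}^\sigma(1-nz\Gamma_R)^{-1}\sA_RX_R .$$
Since $0\le\Gamma_R\le1$, we have $\|\zeta_R\|\lesssim_\sigma z^\sigma\|\sA_RX_R\|\le z^\sigma\Lambda\,\E_R|X|$. In a $y$-split, $(\sA_R^*\zeta)|_{J'}=\sA_{R'}^*\zeta$, so that $\nabla_{R'}\sA_R^*=\Gamma_{R'}-\Gamma_R$. Hence
$$\Theta(\sA_R^*\zeta_R)^2\lesssim_\sigma z^{2\sigma}\Lambda^2\sum_{R\in\mathcal I}|R|\,\alpha_R\,(\E_R|X|)^2 .$$
We have $0\le\mathcal H(R)\le\|\sA_R\|_{HS}^2\le\Lambda^2$. Telescoping \eqref{box} shows that $\sum_{R\in\mathcal I,\,R\subset R_0}|R|\alpha_R\le\Lambda^2|R_0|$ for every $R_0$ in the tree. By the martingale Carleson embedding theorem, the last display is $O_\sigma(z^{2\sigma}\Lambda^4\|X\|_2^2)$. With \eqref{bell} and \eqref{extrap} we conclude that
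$$\Theta(X_R)\lesssim_\sigma(z^{-1/2}+z^\sigma\Lambda^2)\|X\|_2 .$$
The choice $z=\Lambda^{-2/\sigma}/(2\sigma)$ gives \eqref{goal}. This proves (i).

\step{IV}{Stopping times and the remainder}
Fix $\lambda>0$. At each point $(x,y)$ put $\tau_{k_1+1}:=k_1+1$. For $k$ decreasing from $k_1$ to $k_0$, put
$$\tau_k:=\begin{cases}\tau_{k+1}&\text{if }|Z_k-Z_{\tau_{k+1}}|\le\lambda,\\ k&\text{otherwise.}\end{cases}$$
Define $\widetilde Z_k:=Z_k-Z_{\tau_k}$ and $\sn_k:=\#\{j\in[k,k_1]:\tau_j=j\}$. Then $|\widetilde Z_k|\le\lambda$. The functions $\tau_k,\widetilde Z_k,\sn_k$ are constant in $y$ on dyadic intervals of length $2^{v_k}$. Martingale increments between consecutive stopping times are orthogonal, so
\begin{equation}\label{count}
\lambda^2\sum_{x,y}\sn_{k_0}\le\|Z\|_2^2 .
\end{equation}
We claim that, for every finite set $F\subset\Z^2$,
\begin{equation}\label{rem}
\sum_F\sup_j|\mathcal S_j-\mathcal S_{\tau_j}|\lesssim\sN^2\|X\|_2\big(\lambda^2|F|+\lambda|F|^{1/2}\|Z\|_2\big)^{1/2}.
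\end{equation}

For $j\le k<\tau_j$ we have $Z_k-Z_{k+1}=\widetilde Z_k-\widetilde Z_{k+1}$, and $\widetilde Z_{\tau_j}=0$. Summation by parts gives
$$\mathcal S_j-\mathcal S_{\tau_j}=B(X_j,\widetilde Z_j)-\sum_{j\le k<\tau_j}B(X_k-X_{k+1},\widetilde Z_{k+1}).$$
By Doob's inequality, the first term contributes $O(\sN\lambda|F|^{1/2}\|X\|_2)$.

In the second term, choose at each point an index $j=j(x,y)$ that attains the supremum, and expand $B$ into its $\sN^2$ entries. From now until the end of this step, $X$, $Z$ and $\widetilde Z$ denote single coordinates. We have to bound
$$\sum_k\sum_{x,y}(X_k-X_{k+1})\,g_k,\qquad g_k:=f_{3,k}\widetilde Z_{k+1},\qquad f_{3,k}:=f_3\,\one_{j\le k<\tau_j},\qquad|f_3|\le\one_F .$$
Note that $|g_k|\le\lambda\one_F$ and $\sum_k|f_{3,k}-f_{3,k-1}|\le2\cdot\one_F$. With all averages taken in $x$, the sum is at most $\|X\|_2\,\Xi^{1/2}$ in modulus, where
$$\Xi:=\sum_{k=k_0}^{k_1}\big(\|\mathsf E_{u_k}g_k\|_2^2-\|\mathsf E_{u_{k+1}}g_k\|_2^2\big).$$
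Shift the index in the second term and use $\|a\|^2-\|b\|^2\le2|\langle a-b,a\rangle|$. This gives
$$\Xi\le\lambda^2|F|+2\sum_{k>k_0}|\langle g_{k-1}-g_k,\mathsf E_{u_k}g_k\rangle| .$$
Moreover,
$$g_{k-1}-g_k=(f_{3,k-1}-f_{3,k})\widetilde Z_k+f_{3,k}(Z_k-Z_{k+1}).$$
The first summand contributes $O(\lambda^2|F|)$ to $\Xi$.

For the second summand, use Step I with the scalar function $\mathcal U=f_{3,k}$. Then $\Gamma_R$ has kernel $\E_{y\in J}f_{3,k}(x,y)\overline{f_{3,k}(x',y)}$. On $R\in\mathcal I_k$ the function $\widetilde Z_{k+1}$ does not depend on $y$, and $\E_{R'}(Z_{R'}-Z_R)=0$. Therefore
$$\langle f_{3,k}(Z_k-Z_{k+1}),\mathsf E_{u_k}g_k\rangle=\sum_{R\in\mathcal I_k}|R|\,\E_{R'}\E_{x,x'\in I}\,(\Gamma_{R'}-\Gamma_R)(x,x')\,(Z_{R'}-Z_R)(x)\,\overline{\widetilde Z_{k+1}(x')} .$$
By Cauchy--Schwarz and \eqref{Zsq}, the absolute values of these terms sum to at most $\lambda\|Z\|_2(\sum_{R\in\mathcal I}|R|\alpha_R)^{1/2}$. Here $\alpha_R$ is formed with $f_{3,k}$ when $R\in\mathcal I_k$.

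Let $\mathsf H_k(f):=\sum_{R\in\mathcal Q_k}|R|\mathcal H(R)$, formed with $\mathcal U=f$. The quantity $\mathcal H(R)$ is an average of products of four values of $f$ or $\bar f$. Hence $\mathsf H_k(f)\le\|f\|_1$ and $|\mathsf H_k(f)-\mathsf H_k(f')|\le4\|f-f'\|_1$ whenever $|f|,|f'|\le1$. By \eqref{box},
$$\sum_{R\in\mathcal I}|R|\alpha_R\le\sum_k\big(\mathsf H_k(f_{3,k})-\mathsf H_{k+1}(f_{3,k})\big)\le|F|+4\sum_{k>k_0}\|f_{3,k}-f_{3,k-1}\|_1\le9|F| .$$
Thus $\Xi\lesssim\lambda^2|F|+\lambda|F|^{1/2}\|Z\|_2$, which proves \eqref{rem}.

\step{V}{Removal of the exceptional set}
To prove (ii), let $F$ be a finite nonempty set and assume $Z\ne0$. Choose
$$\lambda:=\sN^{-6}\|Z\|_2|F|^{-1/2},\qquad M:=2\sN^{12},\qquad F':=F\setminus\{\sn_{k_0}>M\}.$$
By \eqref{count}, $|F'|\ge\frac12|F|$. The right side of \eqref{rem} is $O(\sN^{-1}\|X\|_2\|Z\|_2)$, and $\sN^{-1}\le\eta$.

It remains to treat $\mathcal S_{\tau_j}$. For $k_0\le k\le k_1$, we have $k\ge\tau_j$ if and only if $\sn_{k+1}<\sn_j$. Hence, on $F'$,
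$$\mathcal S_{\tau_j}=\int_0^1\Big(\sum_{n=1}^Me(-n\beta)\Big)e(\sn_j\beta)\,\mathcal S_{k_0}(X,Z^{[\beta]})\,d\beta,\qquad Z^{[\beta]}:=\sum_ke(-\sn_{k+1}\beta)(Z_k-Z_{k+1}).$$
Here $Z^{[\beta]}$ is a martingale transform of $Z$, so $\|Z^{[\beta]}\|_2\le\|Z\|_2$. The index $j$ enters only through a unimodular factor. Part (i) therefore gives
$$\sum_{F'}\sup_j|\mathcal S_j|\lesssim_\delta\eta\sN^\delta\log M\,\|X\|_2\|Z\|_2 .$$
Applying this to finite subsets $F$ of a level set of $\sup_j|\mathcal S_j|$, and adjusting $\delta$, we obtain (ii).

To prove (iii), let $F$ be any finite subset of $\{\sup_j|\mathcal S_j-\mathcal S_{\tau_j}|>\gamma/2\}$, and put $a:=|F|/V$. By \eqref{rem},
$$\gamma a\lesssim\sN^2(\lambda a^{1/2}+\lambda^{1/2}a^{1/4}).$$
So $a\le\gamma/2$ if $\lambda=\lambda(\gamma,\sN)$ is small enough. Outside this set, every $\gamma$-jump of $\mathcal S_j$ requires a change of $\tau_j$, so $\mathcal N_\gamma(\mathcal S_j)\le\sn_{k_0}$. By \eqref{count}, we have $\sn_{k_0}>M:=2/(\gamma\lambda^2)$ at no more than $\gamma V/2$ points. The proof of Proposition \ref{dyadic} is complete. \qed

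\subsection{The boundedness range and its quasi-Banach extension}

Propositions \ref{nodecay} and \ref{decay}, together with ($*$), show that $\cP$ has norm $O(2^{-cl})$ at the fixed triple. We add this to \eqref{minor} and Proposition \ref{diag}. The sums over $k$, $\vec l$ and $\vec m$ converge, and \eqref{mainest} follows for $1\le r<2$.

Now let the fixed triple be $(p_1,p_2,1)$, and take $1<\kappa<\min(p_1,p_2)$. Then $\kappa<2$. At the triple $(p_1/\kappa,p_2/\kappa,1/\kappa)$ we have the following crude bounds, obtained by treating each pair $(\theta,\vartheta)$ separately.
\begin{itemize}
\item The norm of $\mathcal E_k$ is $O(2^{Ck})$, because $|\mathcal E_k(f_1,f_2)|\lesssim2^{Ck}\mathcal Mf_1\,\mathcal Mf_2$.
\item The norm of $\cW$ is $O(2^{C(l+|\vec m|)})$. Indeed, on the support of $K_k$ we have $|\fd^m_{i,k}(D,t)g|\lesssim2^{|m|}\mathcal M(\widetilde\psi(2^{kd_i-m}D)g)$, where $\widetilde\psi$ is an annular bump equal to $1$ on the support of $\psi$. The Cauchy--Schwarz, Fefferman--Stein and Littlewood--Paley inequalities give the claim.
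\item The norm of $\cP$ is $O(2^{Cl})$, by \eqref{scalar} with $a=1$.
\end{itemize}
Bilinear Riesz--Thorin interpolation remains valid for target exponents below $1$ \cite[Section 7.2]{Gra}. Interpolating with a small weight on this triple preserves the exponential decay of all three families. We sum the pieces using the subadditivity of $\|\cdot\|_r^r$, and obtain \eqref{mainest} at $(p_1/\kappa',p_2/\kappa',1/\kappa')$ for some $\kappa'>1$. The set of pairs $(1/p_1,1/p_2)$ at which \eqref{mainest} holds is convex. It therefore contains a neighborhood of each pair with $r=1$. This proves Theorem \ref{main1}. \qed

\section{The maximal operators and pointwise convergence}

\noindent\textit{Proof of Theorem \ref{main2}.} Use the decomposition of Section 2 at $(2,2,1)$, and put $\mathsf T_j:=\sum_{k\le j}T_k(f_1,f_2)$. By \eqref{split} and \eqref{todyadic},
$$\mathsf T_j=\mathsf T_j^0+\sum_\iota\mathsf T_j^\iota .$$
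The term $\mathsf T^0_j$ collects the $\mathcal E_k$, the diagonal component and the errors $\mathsf e_k$. By \eqref{minor}, Proposition \ref{diag} and \eqref{errsum},
\begin{equation}\label{abs}
\sum_j\|\mathsf T_j^0-\mathsf T_{j-1}^0\|_1\lesssim\|f_1\|_2\|f_2\|_2 .
\end{equation}
The index $\iota$ records $\vec l$, $s$, and one of the two low oscillatory terms. Each $\mathsf T^\iota_j$ has the form $\mathcal S_{k_0}-\mathcal S_{j+1}$, and it vanishes for $j<k_0$. By Proposition \ref{dyadic}(ii) and \eqref{Zs},
\begin{equation}\label{iota}
\big\|\sup_j|\mathsf T_j^\iota|\big\|_{1,\infty}\lesssim2^{-cl-|s|/2}\|f_1\|_2\|f_2\|_2 .
\end{equation}
Since $\|\sum_\iota g_\iota\|_{1,\infty}\le(\sum_\iota\|g_\iota\|_{1,\infty}^{1/2})^2$, the operator $\sup_j|\mathsf T_j|$ maps $\ell^2\times\ell^2$ to $\ell^{1,\infty}$.

The kernel of $\mathsf T_j$ is $\vp(2^{-j}t)/t$. So for $2^j\le N<2^{j+1}$, the difference $H_{\vec P,N}-\mathsf T_j$ is dominated by the averages $\mathcal A_{2^{j+1}}(|f_1|,|f_2|)$ along $\vec P(t)$ and $\vec P(-t)$. Theorem A(ii) now gives \eqref{maxest}.

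Next we show that for every $\gamma>0$ there is $M(\gamma)$ such that
\begin{equation}\label{jumps}
\#\{\mathcal N_\gamma(\mathsf T_j)>M(\gamma)\}\le\gamma V\qquad\text{whenever }\|f_1\|_2^2,\|f_2\|_2^2\le V .
\end{equation}
By \eqref{iota} we can select a finite number $n$ of indices $\iota$, depending only on $\gamma$, such that the sum of all the other $\sup_j|\mathsf T^\iota_j|$ exceeds $\gamma/4$ at no more than $\gamma V/2$ points. Elsewhere, each $\gamma$-jump of $\mathsf T_j$ is a $\gamma/(2n+2)$-jump of $\mathsf T^0_j$ or of one of the selected sequences. For $\mathsf T_j^0$ we use \eqref{abs} and Chebyshev's inequality. For the selected sequences we use Proposition \ref{dyadic}(iii). This proves \eqref{jumps}.

We now transfer to $\Omega$. Let $|f_1|,|f_2|\le1$ on $\Omega$, and put $a_t(\omega):=f_1(U_1^{P_1(t)}\omega)f_2(U_2^{P_2(t)}\omega)$. Apply \eqref{jumps} to the functions $f_i(U_1^{-x}U_2^{-y}\omega)\one_{[-n,n]^2}(x,y)$, with $V=(2n+1)^2$. Integrate in $\omega$, let $n\to\infty$, and then let $k_1\to\infty$. We find that the sequence $\sum_{k\le j}\sum_tK_k(t)a_t$ has infinitely many $\gamma$-jumps on a set of measure at most $\gamma$. These sets increase as $\gamma$ decreases, so they are all null. Hence $\sum_k\sum_tK_k(t)a_t$ converges almost everywhere.

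By Theorem A(ii), for almost every $\omega$ the sequence $b_t:=a_t-a_{-t}$, $t\ge1$, has a Ces\`aro limit $\beta$. Summation by parts shows that $\sum_{t\ge1}K_k(t)b_t\to\beta\log2$ as $k\to\infty$. These are the terms of a convergent series, so $\beta=0$. For $2^j\le N<2^{j+1}$, the kernel $(\one_{t\le N}-\vp(2^{-j}t))/t$, $t\geq1$, is supported in $[2^j,2^{j+1}]$ and has total variation $O(2^{-j})$. Its sum against $b_t$ therefore tends to $0$. This proves the convergence of \eqref{defE} for bounded inputs.

The same transference, followed by Cauchy--Schwarz in $\omega$, carries \eqref{maxest} over to $\Omega$. Since bounded functions are dense in $L^2(\Omega)$, convergence extends to all $f_1,f_2\in L^2(\Omega)$. \qed

\medskip
\noindent\textit{Proof of Corollary \ref{carl}.} Let $f,g:\Z\to\C$ be finitely supported, and let $\lambda:\Z\to\R$ be arbitrary. Put
$$f_1(x,y):=f(x)\one_{[1,n]}(y),\qquad f_2(x,y):=g(x)e(-\lambda(x)y)\one_{[1,n]}(y).$$
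Only finitely many $t$ contribute to $H_{\vec P}(f_1,f_2)$, and this set does not depend on $n$. So for all but $O(1)$ values of $y\in[1,n]$,
$$|H_{\vec P}(f_1,f_2)(x,y)|=|g(x)|\,\Big|\sum_{t\ne0}f(x-P_1(t))\frac{e(\lambda(x)P_2(t))}t\Big| .$$
Apply Theorem \ref{main1} at $(p,p',1)$, divide by $n$, and let $n\to\infty$. Taking the supremum over $\|g\|_{p'}\le1$ and over $\lambda(\cdot)$ proves the corollary. \qed

\begin{thebibliography}{99}

\bibitem{Bou89} J. Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Publ. Math. IH\'ES} 69 (1989).

\bibitem{CDR} M. Christ, P. Durcik and J. Roos. Trilinear smoothing inequalities and a variant of the triangular Hilbert transform. \emph{Adv. Math.} 390 (2021); arXiv:2008.10140.

\bibitem{Cot55} M. Cotlar. A unified theory of Hilbert transforms and ergodic theorems. \emph{Rev. Mat. Cuyana} 1 (1955).

\bibitem{CT19} A. Culiuc and S. Treil. The Carleson embedding theorem with matrix weights. \emph{Int. Math. Res. Not.} (2019).

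\bibitem{Dem07} C. Demeter. Pointwise convergence of the ergodic bilinear Hilbert transform. \emph{Illinois J. Math.} 51 (2007).

\bibitem{DM18} D. Dong and X. Meng. Discrete bilinear Radon transforms along arithmetic functions with many common values. \emph{Bull. Lond. Math. Soc.} 50 (2018).

\bibitem{DFR} P. Durcik, M. Fraccaroli and J. Roos. A curved three-dimensional simplex Hilbert transform. arXiv:2610.24850.

\bibitem{FKLMS} A. Fragkos, B. Krause, M. Lacey, N. Miheisi and Y.-C. Sun. The bilinear Hilbert transform along the primes. arXiv:2611.19335.

\bibitem{Gra} L. Grafakos. \emph{Modern Fourier Analysis}, third edition. Springer, 2014.

\bibitem{GLZ} J. Guo, X. Li and G. Zhan. Boundedness of multilinear Hilbert transforms along moment curves. arXiv:2609.07513.

\bibitem{HsL} M. Hsu and F. Y.-H. Lin. Smoothing inequalities for corner-type bilinear averages: geometric characterization and applications. arXiv:2410.15791.

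\bibitem{HL23} B. Hu and V. Lie. On the curved trilinear Hilbert transform. arXiv:2308.10706.

\bibitem{HL25} B. Hu and V. Lie. On the boundedness of the curved trilinear Hilbert transform and the curved $n$-linear maximal operator in the quasi-Banach regime. arXiv preprint, November 2025.

\bibitem{IW06} A. Ionescu and S. Wainger. $L^p$ boundedness of discrete singular Radon transforms. \emph{J. Amer. Math. Soc.} 19 (2006).

\bibitem{JSW} R. Jones, A. Seeger and J. Wright. Strong variational and jump inequalities in harmonic analysis. \emph{Trans. Amer. Math. Soc.} 360 (2008).

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright. The multilinear circle method and a question of Bergelson. arXiv:2411.09478.

\bibitem{KMSZ} D. Kosz, M. Mirek, W. S{\l}omian and J. Zhang. Remarks on the Ionescu--Wainger multiplier theorem. arXiv:2606.12663.

\bibitem{Kov12} V. Kova\v c. Boundedness of the twisted paraproduct. \emph{Rev. Mat. Iberoam.} 28 (2012).

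\bibitem{Kr24} B. Krause. Discrete analogues in harmonic analysis: a theorem of Stein--Wainger. \emph{J. Funct. Anal.} 287 (2024).

\bibitem{KMT} B. Krause, M. Mirek and T. Tao. Pointwise ergodic theorems for non-conventional bilinear polynomial averages. \emph{Ann. of Math.} 195 (2022).

\bibitem{KR22} B. Krause and J. Roos. Discrete analogues of maximally modulated singular integrals of Stein--Wainger type. \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{KR23} B. Krause and J. Roos. Discrete analogues of maximally modulated singular integrals of Stein--Wainger type: $\ell^p$ bounds for $p>1$. \emph{J. Funct. Anal.} 285 (2023).

\bibitem{Li13} X. Li. Bilinear Hilbert transforms along curves I: the monomial case. \emph{Anal. PDE} 6 (2013).

\bibitem{Lie15} V. Lie. On the boundedness of the bilinear Hilbert transform along ``non-flat'' smooth curves. \emph{Amer. J. Math.} 137 (2015).

\bibitem{Lie18} V. Lie. On the boundedness of the bilinear Hilbert transform along ``non-flat'' smooth curves. The Banach triangle case. \emph{Rev. Mat. Iberoam.} 34 (2018).

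\bibitem{MSW} A. Magyar, E. M. Stein and S. Wainger. Discrete analogues in harmonic analysis: spherical averages. \emph{Ann. of Math.} 155 (2002).

\bibitem{MST} M. Mirek, E. M. Stein and B. Trojan. $\ell^p(\Z^d)$-estimates for discrete operators of Radon type: variational estimates. \emph{Invent. Math.} 209 (2017).

\bibitem{NPTV} F. Nazarov, G. Pisier, S. Treil and A. Volberg. Sharp estimates in vector Carleson imbedding theorem and for vector paraproducts. \emph{J. Reine Angew. Math.} 542 (2002).

\bibitem{OAI} OpenAI. The maximal triangular Hilbert transform at the symmetric point; Annular variation of the triangular Hilbert transform at the symmetric point. Preprints, github.com/openai/math, 2026.

\end{thebibliography}
\end{document}
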